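# Polynomial-Time Numerical Evaluation of Feynman Integrals at Fixed Loop Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Precise predictions for collider processes require Feynman integrals with many legs and mass scales. We prove that at every fixed loop order such integrals can be evaluated in polynomial time. Consider a scalar $L$-loop integral with total propagator power $N_\nu$, four-dimensional external momenta and kinematic data of $\tau$ bits. A deterministic algorithm gives its Laurent coefficients through $\epsilon^K$ with error $2^{-b}$ in $(N_\nu^L+\tau+K)^{O(1)}\,b\log^3 b$ bit operations. The bound covers planar and non-planar graphs in both the Euclidean and the physical region, including thresholds, and it contains no condition number. The error thus falls almost exponentially with the running time, whereas for quasi-Monte Carlo integration it falls as a power. The result is a complexity theorem, and no implementation is reported.

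## 1 Introduction

Measurements of Higgs boson, top quark and jet production at the Large Hadron Collider call for predictions at two or more loops. The virtual corrections consist of Feynman integrals whose numbers of legs and mass scales keep growing, and many of them are not known in closed form. It is therefore important to know how the cost of numerical evaluation depends on the accuracy, the graph and the kinematics.

Sector decomposition [1] reduces a divergent integral to convergent ones, which were first evaluated by Monte Carlo integration. Li, Wang, Yan and Zhao [2] replaced this step by shifted rank-1 lattice rules on a GPU. With $n$ points their convergence rate is close to $O(n^{-1})$, so an error $2^{-b}$ costs about $2^b$ evaluations. Later lattice rules reach higher powers of $1/n$ for smooth integrands [3], and tropical sampling reaches high loop orders at the Monte Carlo rate [4]. For these methods the cost is still exponential in $b$. Sinc sums cost a power of $b$ that grows with the dimension of the sum [5]. For one-loop Euclidean integrals, stretched exponential convergence of a quadrature rule has recently been proved [6].

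The highest precision is obtained from differential equations, for example by auxiliary mass flow [7] or by series expansions [8]. Once an equation and its boundary values are given, the cost is nearly linear in $b$ [9]. The same is known for the volume of a fixed semi-algebraic set [10]. These statements leave open the factor in front, which includes deriving the equation, fixing its boundary values and compensating for the digits lost in solving it. We know of no published bound on this factor for general Feynman integrals.

In this paper we bound the entire cost. At fixed loop order it is polynomial in the number of propagators, the bit length of the kinematics and the order in $\epsilon$. The dependence on $b$ is $b\log^3b$, which is optimal up to the logarithms because $b$ bits have to be written.

Several ingredients are borrowed. Flowing an auxiliary parameter from infinity to zero is the idea of Ref. [7]. Our deformation is by a Fermat polynomial, as used for rational integrals in Ref. [11] and for periods of hypersurfaces in Ref. [12]; the associated reduction goes back to Dwork and Griffiths [13, 14]. Stability rests on Simpson's estimate in Hodge theory [15]. A related comparison of Hodge norms on curves has been used to count zeros of Abelian integrals [16].

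Section 2 states the result and reduces it to integrals with $O(L)$ propagators. Section 3 constructs the algorithm, Section 4 proves its stability, and Section 5 counts the operations. Conclusions follow in Section 6.

## 2 Feynman parameters and partial fractions

For a connected graph with $L\ge1$ loops and $N$ propagators, let

$$
I=\int\prod_{l=1}^L\frac{\mathrm d^Dk_l}{i\pi^{D/2}}\prod_{j=1}^N\frac1{(q_j^2-m_j^2+i0)^{\nu_j}},\qquad D=4-2\epsilon . \tag{1}
$$

The $\nu_j$ are positive integers with sum $N_\nu$. The external momenta are given by rational coordinates in a basis of four vectors with rational scalar products. The $m_j^2$ have rational real and imaginary parts, with $\operatorname{Im}m_j^2\le0$. Let $\tau$ be the total bit length of these kinematic data.

Write $S=x_1+\dots+x_N$, and let $U$ and $F$ be the Symanzik polynomials, of degrees $L$ and $L+1$. We exclude the scaleless case $F\equiv0$ and define

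$$
Z(\alpha)=\int_{\mathbb R_+^N}\prod_{j=1}^N\frac{x_j^{\nu_j-1}\,\mathrm dx_j}{\Gamma(\nu_j)}\,\delta(1-S)\,U^{-\alpha_1}(F-i0)^{-\alpha_2}. \tag{2}
$$

Sufficiently small negative powers of a non-zero polynomial are locally integrable. Hence there is $c>0$ such that Eq. (2) converges for $\operatorname{Re}\alpha_1,\operatorname{Re}\alpha_2<c$. The function $Z$ continues meromorphically [17]; the continuation needed here also follows from Section 3.3.

With $a_1=2L+2-N_\nu$ and $a_2=N_\nu-2L$, the Feynman integral is

$$
I(\epsilon)=(-1)^{N_\nu}\,\Gamma(a_2+L\epsilon)\;[\rho^0]\,Z\big(a_1-(L+1)\epsilon,\;a_2+L\epsilon+\rho\big). \tag{3}
$$

Here $[\rho^0]$ is the constant Laurent coefficient at $\rho=0$, for small $\epsilon\neq0$. Whenever $\epsilon$ regulates the integral there is no pole in $\rho$, and Eq. (3) is the usual Feynman parameter formula. Otherwise it gives the finite part in an additional analytic regulator.

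**Theorem 1.** *For $K\ge0$ and $b\ge2$, a deterministic algorithm computes all Laurent coefficients of $I(\epsilon)$ through $\epsilon^K$, with absolute error at most $2^{-b}$, in*

$$
(N_\nu^L+\tau+K)^{O(1)}\;b\log^3b \tag{4}
$$

*bit operations. All implied constants are absolute.*

We first reduce the number of propagators by partial fractions, in the measure form familiar from multivariate splines [18]. Group the propagators into branches, in which the loop part $\ell$ of the momentum is the same up to sign, and write $q_j=\pm(\ell+r_j)$. There are at most $3L-3$ branches with $\ell\neq0$ if $L\ge2$, and one if $L=1$. Including $\ell=0$, there are at most $3L$.

Assign to propagator $j$ the vector

$$
v_j=\big(1,\;r_j,\;\operatorname{Re}m_j^2-r_j^2,\;\operatorname{Im}m_j^2\big)\in\mathbb Q^7,
$$

using a separate copy of $\mathbb Q^7$ for each branch. The quadratic form $\sum_jx_j(m_j^2-q_j^2)$ depends on $x$ only through $\sum_jx_jv_j$. Therefore so do $U$ and $F$, and so does $S$.

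For $\operatorname{Re}\alpha_1,\operatorname{Re}\alpha_2<0$, replacing $\delta(1-S)$ by $e^{-S}$ multiplies $Z$ by $\Gamma(N_\nu-L\alpha_1-(L+1)\alpha_2)$. The resulting integral depends on the $\nu_j$ only through the image of the measure $\prod_j x_j^{\nu_j-1}\mathrm dx_j/\Gamma(\nu_j)$ under $x\mapsto\sum_j x_jv_j$. This image has Laplace transform $\prod_j(\xi\cdot v_j)^{-\nu_j}$. Since the Laplace transform is injective, every partial fraction identity between such products with the same $N_\nu$ is an identity between the corresponding functions $Z(\alpha)$.

Suppose that the vectors in a product are linearly dependent. Take a minimal dependent set, with smallest index $j_0$ and relation $v_{j_0}=\sum_jc_jv_j$, and multiply the product by

$$
1=\sum_jc_j\,\frac{\xi\cdot v_j}{\xi\cdot v_{j_0}} .
$$

This preserves $N_\nu$ and the span of the vectors present, and it lowers $\sum_jj\nu_j$.

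Within each branch we introduce the factors one at a time, reduce fully, and collect equal terms. A term then never contains more than eight distinct vectors, so there are $N_\nu^{O(1)}$ terms. Each new factor needs at most $NN_\nu$ rounds. The $c_j$ are ratios of minors of order at most seven, and there are polynomially many such minors. All coefficients therefore have bit length $(N_\nu+\tau)^{O(1)}$.

Multiplying the branches expresses $Z$ as a combination of $N_\nu^{O(L)}$ integrals of the form (2). Each has the same $N_\nu$ and retains $N'\le21L$ variables, the others being set to zero. Since the span is preserved, $U$ and $F$ remain non-zero. As $U$ is multilinear, $N'\ge L$, and so $((L+2)N_\nu/N')^{N'}\le(3N_\nu)^{21L}$. Theorem 1 thus follows by applying the next statement to each term, with polynomially many guard bits.

**Theorem 2.** *Let $U,F$ be non-zero homogeneous polynomials of degrees $L,L+1$ in $N\ge L$ variables, with $U>0$ and $\operatorname{Im}F\le0$ for positive $x$. Let their coefficients be in $\mathbb Q(i)$, with at most $\tau$ bits over a common denominator. Put*

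$$
W=\big((L+2)N_\nu/N\big)^N+\tau+K .
$$

*Then the coefficients of Eq. (3) through $\epsilon^K$ can be computed with error at most $2^{-b}$ in $W^{O(1)}b\log^3b$ bit operations.*

From now on $P$ denotes a bound $W^{O(1)}$, whose absolute exponent may change between occurrences. A matrix of rational functions in at most three variables has *size $P$* if its dimensions, degrees and coefficient bit lengths, over a common denominator, are at most $P$. Exact linear algebra on such matrices takes $P$ bit operations and gives results of size $P$.

## 3 Fermat deformation

### 3.1 Deformed integral

Add two variables $t_1=x_{N+1}$ and $t_2=x_{N+2}$, keeping $S=x_1+\dots+x_N$. Put $n=N+2$ and $d=L+2$, and define the homogeneous polynomials of degree $d$

$$
f=t_1SU+it_2F+S^d,\qquad G=\sum_{i=1}^nx_i^d,\qquad f_\eta=f+\eta G .
$$

On the positive orthant $\operatorname{Re}f\ge0$. For $\operatorname{Re}\eta>0$ and a polynomial $g$, let

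$$
\lambda(g)=\int_{\mathbb R_+^n}g\;t_1^{\delta_1}t_2^{\delta_2}\,e^{-f_\eta}\,\mathrm d^nx,\qquad \delta_j=\alpha_j-a_j .
$$

A monomial of degree $p$ in $k$ variables is given the *weight* $(p+k)/d$. Only integer weights will occur.

Put $\nabla_i=\partial_i-\partial_if_\eta$ and $u_j=\max(0,1-a_j)$. Choose $0\le\gamma<d$ such that $d$ divides $N_\nu+\gamma+2$, and set

$$
g_0=S^\gamma\prod_{j=1}^Nx_j^{\nu_j-1}\;t_1^{a_1+u_1-1}t_2^{a_2+u_2-1}\,(-\nabla_{N+1})^{u_1}(-\nabla_{N+2})^{u_2}\,1 .
$$

Since $a_1+a_2=2$, every monomial of $g_0$ has integer weight, of order $O(N_\nu)$. The deformed integral is $J(\eta;\alpha)=\lambda(g_0)$. It is holomorphic for $\operatorname{Re}\eta>0$ and $\operatorname{Re}(\alpha_j+u_j)>0$, which includes $\delta=0$.

Call $\alpha$ *small* if $0<\operatorname{Re}\alpha_j<c$, where we take $c<1/(2L+2)$. For small $\alpha$ we claim that

$$
\lim_{\eta\to0^+}J(\eta;\alpha)=E(\alpha)Z(\alpha), \tag{5}
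$$

where, with $\kappa=N_\nu+\gamma-(L+1)(\alpha_1+\alpha_2)$,

$$
E(\alpha)=\frac{e^{-i\pi\alpha_2/2}}{d}\,\Gamma(\alpha_1+u_1)\,\Gamma(\alpha_2+u_2)\,\Gamma(\kappa/d)\prod_{j=1}^N\Gamma(\nu_j).
$$

To prove this, integrate by parts $u_j$ times in $t_j$. This gives a factor $\Gamma(\alpha_j+u_j)/\Gamma(\alpha_j)$ and leaves

$$
\int_0^\infty t^{\alpha_j-1}e^{-t\beta_j-\eta t^d}\,\mathrm dt,\qquad \beta_1=SU,\quad\beta_2=iF .
$$

For $\beta_j\ne0$, rotate the contour by the angle $\pi/(4d)$, in the direction that turns $t\beta_j$ towards the positive axis. The integral is then bounded by a constant times $|\beta_j|^{-\operatorname{Re}\alpha_j}$, uniformly in $\eta>0$, and it tends to $\Gamma(\alpha_j)\beta_j^{-\alpha_j}$. Dominated convergence now applies to the remaining variables. The radial integral $\int_0^\infty S^{\kappa-1}e^{-S^d}\mathrm dS=\Gamma(\kappa/d)/d$ completes Eq. (5).

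### 3.2 Differential equation

Let $\delta_{(i)}=0$ for $i\le N$ and $\delta_{(N+j)}=\delta_j$. Near $\delta=0$, integration by parts and differentiation give

$$
\lambda(T_ih)=0,\qquad \partial_\eta\lambda(h)=-\lambda(Gh),\qquad T_ih:=\nabla_i(x_ih)+\delta_{(i)}h, \tag{6}
$$

for polynomials $h$ independent of $\eta$. The operators $T_i$ commute with each other and with $\partial_\eta-G$.

Let $\mathcal B$ be the set of monomials $x^\mu$ of integer weight with all $\mu_i\le d-1$. For any other monomial of integer weight, take the first $i$ with $\mu_i\ge d$ and put $h=x^\mu/x_i^d$. Then

$$
T_ih=-d\,\eta\,x^\mu-h\,x_i\partial_if+(\mu_i-d+1+\delta_{(i)})\,h .
$$

Collect the monomials of weight $w$ outside $\mathcal B$ into a vector $X_w$. Modulo the images of the $T_i$, these relations read

$$
(d\,\eta+A_w)X_w\equiv\text{(elements of $\mathcal B$ of weight $w$)}+\text{(terms of weight $w-1$)}, \tag{7}
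$$

where $A_w$ is a constant matrix. The determinant of $d\,\eta+A_w$ is a non-zero polynomial in $\eta$, however singular $f$ may be. Equation (7) therefore reduces every polynomial of integer weight to $\mathcal B$.

We use weights up to $w_{\max}=O(N_\nu)$, chosen to cover $n+1$ and the weights in $g_0$. The number of monomials involved is at most $\binom{dw_{\max}}n\le P$. For the vector $Y=(\lambda(x^\mu))_{\mu\in\mathcal B}$ we obtain

$$
\partial_\eta Y=M(\eta,\delta)\,Y,\qquad J=\mathbf c(\eta,\delta)\,Y . \tag{8}
$$

The matrix $M$ and the row vector $\mathbf c$ have size $P$ and are polynomial in $\delta$.

A similar reduction is needed on each coordinate face. For $\sigma\subset\{1,\dots,n\}$, let $f_\sigma$, $G_\sigma$ and $\nabla_i^\sigma$ be obtained from $f_\eta$, $G$ and $\nabla_i$ by setting the variables outside $\sigma$ to zero. Let $\mathcal B_\sigma$ consist of the monomials in the $|\sigma|$ remaining variables that have integer weight and all exponents at most $d-2$. The expressions $\nabla_i^\sigma(x^\mu/x_i^{d-1})$ reduce the other monomials to $\mathcal B_\sigma$ as in Eq. (7), with matrices $d\,\eta+A_{\sigma,w}$. Define

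$$
\Delta(\eta)=\eta\prod_{w\le w_{\max}}\Big[\det(d\,\eta+A_w)\prod_\sigma\det(d\,\eta+A_{\sigma,w})\Big],
$$

and let $\Xi$ be its zero set. This polynomial has size $P$, and its leading coefficient is at least $1$. All poles in Eq. (8) lie in $\Xi$.

By Cauchy's bound, the non-zero elements of $\Xi$ have moduli between $2^{-P}$ and $2^P$. Fix $\eta_*=2^{-P}$ such that the disc $|\eta|\le4\eta_*$ meets $\Xi$ only at zero.

### 3.3 Removing the deformation

The limit (5) need not exist near $\delta=0$. We continue it by a recurrence for a Mellin transform, in the spirit of Bernstein's argument [17].

Put $\vartheta=\eta\partial_\eta$. Then $\vartheta^lJ=\mathbf c_lY$, with $\mathbf c_0=\mathbf c$ and $\mathbf c_{l+1}=\vartheta\mathbf c_l+\eta\,\mathbf c_lM$. The first $|\mathcal B|+1$ of these vectors are linearly dependent. After clearing denominators and dividing by a power of $\eta$, this gives an equation of size $P$,

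$$
\sum_{j\ge0}\eta^jp_j(\vartheta,\delta)\,J=0,\qquad p_0\not\equiv0 . \tag{9}
$$

By analyticity it holds on the convex domain

$$
\Lambda=\{\alpha:\ \operatorname{Re}(\alpha_j+u_j)>0,\ \operatorname{Re}\delta_j<u_j+1\},
$$

which contains both $\delta=0$ and all small $\alpha$.

Use $|e^{-f}|\le1$ and rescale $x$ by $\eta^{-1/d}$. This shows that $\vartheta^lJ=O(\eta^{-w_0})$ as $\eta\to0^+$, locally uniformly on $\Lambda$, with $w_0=w_{\max}+u_1+u_2+2$. Hence

$$
\mathcal M(z)=\int_0^1s^{z-1}J(\eta_*s;\alpha)\,\mathrm ds
$$

is holomorphic for $\operatorname{Re}z>w_0$. Integrating Eq. (9) by parts gives

$$
\sum_j\eta_*^j\,p_j(-z-j,\delta)\,\mathcal M(z+j)=\sum_l\tilde p_l(z,\delta)\,\vartheta^lJ(\eta_*),
$$

with polynomials $\tilde p_l$ of size $P$. Apply this at $z,z+1,\dots,z+w_0$ to eliminate $\mathcal M(z+1),\dots,\mathcal M(z+w_0)$. The result is

$$
z\,B(z,\delta)\,\mathcal M(z)=\mathcal A(z,\delta),\qquad B=\prod_{j=0}^{w_0}p_0(-z-j,\delta). \tag{10}
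$$

Here $\mathcal A$ is a combination of the $\vartheta^lJ(\eta_*)$ and of the $\mathcal M(z+j)$ with $w_0<j\le P$, with polynomial coefficients of size $P$. In particular, $\mathcal A$ is holomorphic for $\operatorname{Re}z>-1$ and $\alpha\in\Lambda$.

Let $z^{l_0}B_1(\delta)$ be the lowest non-zero term of $B$ in $z$, and let $\mathcal A_1$ be the coefficient of $z^{l_0}$ in $\mathcal A$. For small $\alpha$, Eq. (5) shows that $\mathcal M$ is holomorphic for $\operatorname{Re}z>0$ and that $z\mathcal M(z)\to EZ$ as $z\to0^+$. Dividing Eq. (10) by $z^{l_0}$ and taking this limit yields

$$
Z(\alpha)=\frac{\mathcal A_1(\delta)}{B_1(\delta)\,E(\alpha)} . \tag{11}
$$

Since $1/E$ is entire, the right-hand side is the meromorphic continuation of $Z$ to $\Lambda$. The poles come from the exactly known polynomial $B_1$, so no numerical test for zero is required.

Now substitute $\delta=(-(L+1)\epsilon,\,L\epsilon+\rho)$. The function $1/B_1$ has a pole of order at most $P$ in $\rho$. Its coefficients of $\rho^{-l}$, for $l\ge0$, are rational functions of $\epsilon$ of size $P$. Consequently Eq. (3), through $\epsilon^K$, needs only the Taylor coefficients of $\mathcal A$ and $1/E$ up to a total order $K'\le P$. Each enters with a factor of modulus at most $2^P$.

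The algorithm is as follows.

1. Construct Eqs. (8)–(10) by exact linear algebra, and determine $K'$.
2. Evaluate the Taylor coefficients of $Y$ in $\delta$ at large $\eta$, starting from products of Gamma functions.
3. Continue them to $\eta_*$ by power series, within the half-plane $\operatorname{Re}\eta>0$.
4. Obtain the Taylor coefficients of the $\mathcal M(z+j)$ from loops around $\eta=0$.
5. Insert the results into Eqs. (11) and (3).

## 4 Numerical stability

The main difficulty is the loss of digits in steps 3 and 4. The entries of $M$ can be as large as $2^P$. Gronwall's inequality then permits a loss of $2^P$ digits, which would destroy the polynomial bound. We show that at most $P$ digits are lost.

Put $M_0=M(\eta,0)$. A *triangular extension* is a linear system of size $P$, with poles in $\Xi$, that is block triangular with diagonal blocks $M_0$ or $0$. The Taylor coefficients of $Y$ through order $K'$ satisfy such a system. A path is *admissible* if on it

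$$
|\eta|\le2^P,\qquad \operatorname{dist}(\eta,\Xi)\ge2^{-P},\qquad\int\frac{|\mathrm d\eta|}{\operatorname{dist}(\eta,\Xi)}\le P .
$$

**Proposition 3.** *Every triangular extension has the following properties.*

*(a) Its transition matrix along an admissible path has norm at most $2^P$.*

*(b) On sectors at $\eta=0$ its solutions grow at most as a power of $1/|\eta|$. The eigenvalues of the monodromy around zero are roots of unity of order at most $2d^{2n}$.*

Both properties pass from the diagonal blocks to a block triangular system of size $P$ with poles in $\Xi$. Indeed, variation of constants gives a series of iterated integrals that terminates after at most $P$ terms. On an admissible path, the length and the off-diagonal entries are at most $2^P$, so each term is at most $2^P$. The same series preserves power growth, and the monodromy is block triangular. It therefore suffices to treat $M_0$, and we set $\delta=0$ in this section.

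### 4.1 Decomposition into faces

We first check that, for $\eta\notin\Xi$, the set $\mathcal B$ is a basis of the polynomials of integer weight modulo the images of the $T_i$.

There is no monomial of weight $n+1$ in $\mathcal B$. By Eq. (7), the ideal generated by the $x_i\partial_if_\eta$ thus contains all monomials of that weight. These $n$ generators therefore form a regular sequence, and the quotient ring has Hilbert series $(1+t+\dots+t^{d-1})^n$. Since $\mathcal B$ spans the quotient in integer weights, it is a basis there. It also spans modulo the $T_i$, by induction on the weight.

Suppose that a non-zero combination of $\mathcal B$ equals $\sum_iT_ih_i$, and choose the $h_i$ with the lowest possible top weight. Their top parts satisfy $\sum_ih_i^{\rm top}x_i\partial_if_\eta=0$, because $\mathcal B$ is independent modulo the ideal. By regularity, $h_i^{\rm top}=\sum_jc_{ij}x_j\partial_jf_\eta$ with antisymmetric $c_{ij}$. Replacing $h_i$ by $h_i+\sum_jT_jc_{ij}$ lowers the top weight and leaves the sum unchanged. This is a contradiction.

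Hence every solution of $\partial_\eta Y=M_0Y$ defines a linear functional $\lambda$ that vanishes on the images of the $T_i$. It obeys the second relation in Eq. (6) on $\mathcal B$, by the definition of $M_0$. It then obeys it on all polynomials of integer weight, because $\partial_\eta-G$ commutes with the $T_i$.

For a polynomial $h$ of integer weight on the face $\sigma$, define

$$
\lambda_\sigma(h)=\lambda\Big(\prod_{i\notin\sigma}\nabla_i\;h\Big).
$$

The $\nabla_i$ commute, and $\lambda(\nabla_i(x_i\,\cdot\,))=0$. Multiples of $x_i$ with $i\notin\sigma$ therefore drop out of this expression, which gives

$$
\lambda_\sigma(\nabla_j^\sigma h)=\lambda_{\sigma\setminus j}(h|_{x_j=0}),\qquad\partial_\eta\lambda_\sigma(h)=-\lambda_\sigma(G_\sigma h).
$$

Let $y_\sigma=(\lambda_\sigma(x^\mu))_{\mu\in\mathcal B_\sigma}$. Reducing on $\sigma$, and then on its smaller faces, we find

$$
\partial_\eta y_\sigma=M_\sigma y_\sigma+\sum_{\sigma'\subsetneq\sigma}M_{\sigma\sigma'}y_{\sigma'},\qquad Y=R_1y,\qquad y=R_2Y . \tag{12}
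$$

Here $y$ collects all the $y_\sigma$, and the last relation follows from Eq. (7). Only weights up to $n$ occur, and all matrices have size $P$ with poles in $\Xi$.

The transition matrix for $Y$ is that for $y$, multiplied by $R_1$ on the left and $R_2$ on the right. Also, $R_2$ embeds the solutions for $Y$ into those for $y$, compatibly with monodromy. It remains to prove (a) and (b) for each $M_\sigma$. We have $M_\emptyset=0$, and $\mathcal B_\sigma$ is empty if $|\sigma|=1$. So assume $k=|\sigma|\ge2$.

### 4.2 Bounds from the Hodge metric

The set $\mathcal B_\sigma$ has no monomial of weight $k$. Inverting $d\,\eta+A_{\sigma,k}$ therefore writes each $x_i^{k(d-1)}$ as a combination of the $\partial_jf_\sigma$. It follows that

$$
\min_{|x|=1}|\operatorname{grad}f_\sigma|\ge2^{-P}(1+|\eta|)^{-P}|\Delta(\eta)| . \tag{13}
$$

Thus $X_\eta=\{f_\sigma=0\}\subset\mathbb P^{k-1}$ is smooth for $\eta\notin\Xi$. As in Section 4.1, $\mathcal B_\sigma$ is a basis of its Jacobian ring in integer weights. For homogeneous $h$ of weight $w$, put

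$$
e(h)=(w-1)!\,\operatorname{Res}\frac{h\,\Omega}{f_\sigma^w}\in H^{k-2}_{\rm prim}(X_\eta),
$$

where $\Omega$ is the contraction of $\mathrm dx_1\wedge\dots\wedge\mathrm dx_k$ with the Euler field $\mathcal E=\sum_jx_j\partial_j$. We use the following known results.

- **Griffiths [14].** The classes $e_\mu=e(x^\mu)$, $\mu\in\mathcal B_\sigma$, form a basis of the primitive cohomology. They satisfy $e(\nabla_j^\sigma h)=0$, and the Gauss–Manin derivative of $e(h)$ is $-e(G_\sigma h)$. Hence the solutions of $\partial_\eta y=M_\sigma y$ are $y_\mu=\int_{X_\eta}\varphi\wedge e_\mu$, with $\varphi$ a flat section.
- **Regularity and monodromy theorems [19].** The Gauss–Manin connection has regular singularities, and its local monodromy eigenvalues are roots of unity.
- **Carlson–Griffiths [20].** On the Fermat hypersurface $G_\sigma=0$, the product $\int e_\mu\wedge e_{\mu'}$ has modulus $(2\pi)^{k-2}d^{1-k}$ if $\mu_i+\mu_i'=d-2$ for all $i$. The other products vanish by the diagonal symmetries.
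- **Simpson's estimate, in the form given by Sabbah and Schnell [15].** For a polarised variation of Hodge structure of rank $r$ on $0<|t|<1$, the Higgs field $\theta$ has Hodge norm at most $\frac12\binom{r+1}3^{1/2}\big/\big(|t|\log(1/|t|)\big)$.

The monodromy preserves a lattice of rank $r\le d^n$. An eigenvalue of order $q$ has degree at least $\sqrt{q/2}$ over $\mathbb Q$, so $q\le2d^{2n}$. This proves (b).

For (a), let $\|\cdot\|$ be the Hodge norm. On primitive middle cohomology it is the $L^2$ norm of the harmonic representative in the Fubini–Study metric. It is thus at most the $L^2$ norm of any smooth representative, and it bounds the cup product.

The flat connection is a metric connection plus $\theta+\theta^*$. Apply Simpson's estimate on a punctured disc of radius $\operatorname{dist}(\eta,\Xi)/2$, placed so that $\eta$ lies at $t=1/2$. For a flat section this gives

$$
\big|\,\mathrm d\log\|\varphi\|\,\big|\le O(r^{3/2})\,\frac{|\mathrm d\eta|}{\operatorname{dist}(\eta,\Xi)} . \tag{14}
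$$

So $\|\varphi\|$ changes by a factor of at most $2^P$ along an admissible path. We must still compare it with the norm of the vector $y$.

*Upper bound on the basis.* On $\mathbb C^k\setminus\{0\}$ take the vector field

$$
V=|\operatorname{grad}f_\sigma|^{-2}\sum_j\overline{\partial_jf_\sigma}\;\partial_j,\qquad V(f_\sigma)=1 .
$$

With $\mathcal L_V$ the Lie derivative, let $\Phi_j=\mathcal L_V^j(x^\mu\,\mathrm dx_1\wedge\dots\wedge\mathrm dx_k)$. These forms are closed and satisfy $\mathrm df_\sigma\wedge\Phi_j=0$. Consequently $\Phi_j=\mathrm df_\sigma\wedge\iota_V\Phi_j$, and

$$
\mathrm d\Big(\frac{\iota_V\Phi_j}{f_\sigma^p}\Big)=\frac{\Phi_{j+1}}{f_\sigma^p}-p\,\frac{\Phi_j}{f_\sigma^{p+1}} .
$$

Let $w<k$ be the weight of $x^\mu$. For $p=w-1-j$, the form in brackets is invariant under complex rescaling and is annihilated by $\iota_{\bar{\mathcal E}}$. After contraction with $\mathcal E$, the identity therefore descends to projective space. Applying it for $j=0,\dots,w-2$ reduces the pole to a simple one. Leray's residue formula [21] then shows that $e_\mu$ is represented by the smooth form $-\iota_{\mathcal E}\iota_V\Phi_{w-1}$ restricted to $X_\eta$.

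The coefficients of this form are polynomials of degree at most $P$ in $x$, $\bar x$, $\eta$, $\bar\eta$ and $|\operatorname{grad}f_\sigma|^{-2}$, with coefficients at most $2^P$. The volume of $X_\eta$ is $d\,\pi^{k-2}/(k-2)!$. By Eq. (13),

$$
\|e_\mu\|\le2^P(1+|\eta|)^P|\Delta(\eta)|^{-P}\qquad\text{for all }\eta\notin\Xi . \tag{15}
$$

*Lower bound on the pairing.* The matrix $Q_{\mu\mu'}=\int_{X_\eta}e_\mu\wedge e_{\mu'}$ is holomorphic, single-valued and invertible outside $\Xi$. By Eq. (15), there is an integer $l\le P$ for which $\Delta^l\det Q$ is a polynomial of degree at most $P$. All its zeros lie in $\Xi$.

Dividing $f_\sigma$ by $\eta$ multiplies $e_\mu$ by $\eta^w$, and $f_\sigma/\eta\to G_\sigma$ as $\eta\to\infty$. By the Carlson–Griffiths formula, the leading coefficient of our polynomial thus has modulus at least $d^{(1-k)r}\ge2^{-P}$. Factorising the polynomial shows that $|\det Q|\ge2^{-P}$ on an admissible path. With Eq. (15), this gives $\|Q^{-1}\|\le2^P$ there.

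Now write $\varphi=\sum_\mu\varphi_\mu e_\mu$, so that $y_{\mu'}=\sum_\mu\varphi_\mu Q_{\mu\mu'}$. On an admissible path the two bounds imply

$$
2^{-P}|y|\le\|\varphi\|\le2^P|y| .
$$

Together with Eq. (14), this proves (a) and completes the proof of Proposition 3.

## 5 Complexity results

### 5.1 Continuation along a path

Approximate the roots of $\Delta$ to $P$ bits, which takes $P$ operations [22]. Let $p=\deg\Delta$, and consider the $4p+1$ rays with directions $1+i\omega$, where $\omega=0,1/(4p),\dots,1$. Their angular spacing is at least $1/(8p)$. We can therefore find one that makes an angle of at least $1/(32p)$ with every non-zero root. On this ray $\operatorname{dist}(\eta,\Xi)\ge|\eta|/P$.

Follow the ray from $\eta_0=2^P(1+i\omega)$ to $\eta_*(1+i\omega)$, and then go straight to $\eta_*$. This path is admissible and lies in $\operatorname{Re}\eta>0$. Up to $P$ turns around the square with vertices $\pm\eta_*,\pm i\eta_*$ also form an admissible path.

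Divide each path into at most $P$ steps, with endpoints in $\mathbb Q(i)$ of $P$ bits. Choose every step no longer than a quarter of the distance from its starting point to $\Xi$. On the disc whose radius is half that distance, Proposition 3(a) bounds the transition matrix by $2^P$. By Cauchy's inequality, the $j$-th Taylor term of the step is at most $2^{P-j}$. Thus $b+P$ terms suffice.

Clearing denominators in the differential equation gives a recurrence of size $P$ for these terms, whose coefficients are linear in $j$. As in Ref. [9], a partial sum is then read off from a product of $b+P$ rational matrices of dimension at most $P$. Their entries have $P+O(\log b)$ bits over a common denominator.

Evaluate this product by a balanced tree. The tree has depth $O(\log(b+P))$, and each level contains at most $P\,b\log b$ bits. Integers of $m$ bits can be multiplied in $O(m\log m)$ operations [23], so one step costs $P\,b\log^3b$. There are at most $P$ steps, each with norm at most $2^P$. A working precision of $b+P$ bits therefore suffices for the whole path.

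### 5.2 Boundary values

Put $\xi=1/\eta$. For $x^\mu$ of weight $w$, rescaling the variables gives

$$
\tilde Y_\mu(\xi):=\eta^{\,w+(\delta_1+\delta_2)/d}\,Y_\mu=\int_{\mathbb R_+^n}x^\mu t_1^{\delta_1}t_2^{\delta_2}e^{-G-\xi f}\,\mathrm d^nx .
$$

This is holomorphic near $\xi=0$, where

$$
\tilde Y_\mu(0)=\prod_{i=1}^n\frac1d\,\Gamma\Big(\frac{\mu_i+1+\delta_{(i)}}d\Big). \tag{16}
$$

The reduction (7) for $G+\xi f$ involves the matrices $d+\xi A_w$, which are invertible at $\xi=0$. The Taylor coefficients of $\tilde Y$ in $\delta$ thus satisfy a system of size $P$ for which $\xi=0$ is an ordinary point. On a sufficiently small disc of radius $2^{-P}$, Gronwall's inequality bounds its transition matrix by $2$. Choose $\eta_0$ so that $1/\eta_0$ lies within half this radius. One series step as in Section 5.1 then gives $Y(\eta_0)$.

All Gamma factors in Eqs. (3), (11) and (16) reduce, by the functional equation, to expansions at the points $1/d,\dots,1$. For these we use

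$$
\Gamma(x)=H^xe^{-H}\sum_{j\ge0}\frac{H^j}{x(x+1)\cdots(x+j)}+\int_H^\infty t^{x-1}e^{-t}\,\mathrm dt .
$$

Take an integer $H=O(b+P)$, keep $O(H)$ terms and drop the integral. The error is below $2^{-b-P}$ on discs of radius $1/(2d)$ about these points, and Cauchy's inequality controls the Taylor coefficients. A balanced product over truncated power series again costs $P\,b\log^3b$. The constant $\pi$ and the required logarithms and exponentials are no more expensive [24].

### 5.3 Integration up to the singular point

The integrals $\mathcal M(z+j)$ extend to $\eta=0$. We convert them into loops, as for the Hankel and Pochhammer contours.

Let $\psi(\eta)$ be a Taylor coefficient of $J$ in $\delta$, of order at most $K'$. It is a rational combination of the components of a solution of a triangular extension, of dimension $r'\le P$. By Proposition 3(b), the monodromy of this system is annihilated by

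$$
\chi(t)=\prod_{q=1}^{2d^{2n}}(t^q-1)^{r'}=\sum_p\chi_pt^p ,
$$

which is a polynomial of size $P$.

Let $\psi_p$ be the continuation of $\psi$ after $p$ anticlockwise turns around zero, so that $\sum_p\chi_p\psi_p=0$. Define

$$
\mathcal M_p(z)=\int_0^1s^{z-1}\psi_p(\eta_*s)\,\mathrm ds,\qquad O_p(z)=\oint_{p\text{ turns}}s^{z-1}\psi(\eta_*s)\,\mathrm ds ,
$$

where the loop starts at $s=1$. For large $\operatorname{Re}z$, all the $\mathcal M_p$ converge by Proposition 3(b). Cauchy's theorem then gives $O_p=e^{2\pi ipz}\mathcal M_p-\mathcal M_0$. Since $\sum_p\chi_p\mathcal M_p=0$, we obtain

$$
\chi(e^{-2\pi iz})\,\mathcal M_0(z)=-\sum_p\chi_p\,e^{-2\pi ipz}\,O_p(z). \tag{17}
$$

The right-hand side is entire, so Eq. (17) holds throughout $\operatorname{Re}z>w_0$.

At an integer $z$, the function $\chi(e^{-2\pi iz})$ vanishes to the known order $2d^{2n}r'$. Its leading Taylor coefficient has modulus at least $1$, and its first $P$ coefficients are at most $2^P$. Power series division therefore gives the required coefficients of $\mathcal M_0$ from the first $P$ coefficients of the $O_p$, with a loss of at most $P$ bits.

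The Taylor coefficients of $O_p$ at an integer $j$ are the loop integrals of $s^{j-1}(\log s)^l\psi/l!$. Adjoin as new unknowns the components of the solution multiplied by $(\log s)^l/l!$, together with these integrals. The enlarged system is again a triangular extension, so Section 5.1 evaluates it around the square.

### 5.4 Total cost

Step 1 of the algorithm costs $P$ operations. Steps 2–4 each cost $P\,b\log^3b$, by Sections 5.1–5.3. Step 5 consists of at most $P$ arithmetic operations on numbers of $b+P$ bits. All intermediate values and error amplification factors are at most $2^P$, so $P$ guard bits ensure a final error below $2^{-b}$. This proves Theorem 2, and hence Theorem 1.

Equivalently, after $T$ bit operations, with $T$ above a polynomial threshold, the error is at most

$$
\exp\!\left(-\frac{T}{(N_\nu^L+\tau+K)^{O(1)}\log^3T}\right).
$$

This is to be compared with the error close to $T^{-1}$ of Ref. [2] and the higher powers of Ref. [3].

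The bound applies in particular to the one-loop box and to the planar and non-planar double boxes for Higgs pair production treated in Ref. [2]. There, slow convergence of the box was observed at the threshold $s=4M_t^2$. Here the kinematics enter the cost only through their bit length. The point $s=4M_t^2$ is therefore covered by the same bound as any other, and a point at distance $2^{-p}$ from it costs a factor polynomial in $p$.

## 6 Conclusion

We have shown that dimensionally regulated scalar Feynman integrals can be evaluated in polynomial time at each fixed loop order, at a cost nearly linear in the number of digits. The bound includes the construction of the differential equation, its boundary values, the passage to the physical region and the extraction of the poles. It holds for any number of legs and for all rational kinematics, including Landau singularities.

The guarantee concerns the absolute error. The exponent in Eq. (4) has not been optimised, and the auxiliary system is in general much larger than a basis of master integrals. We therefore make no claim that the algorithm is faster than existing programs at the few digits needed in phenomenology. Replacing the Fermat polynomial by a deformation adapted to the Newton polytope of the graph is a natural next step towards a practical version.

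## References

[1] T. Binoth and G. Heinrich, Nucl. Phys. B **585**, 741 (2000).

[2] Z. Li, J. Wang, Q.-S. Yan and X. Zhao, Chin. Phys. C **40**, 033103 (2016), arXiv:1508.02512.

[3] S. Borowka et al., Comput. Phys. Commun. **240**, 120 (2019); G. Heinrich et al., Comput. Phys. Commun. **295**, 108956 (2024).

[4] M. Borinsky, arXiv:2008.12310; M. Borinsky, H. J. Munch and F. Tellander, arXiv:2302.08955.

[5] R. Easther, G. Guralnik and S. Hahn, Phys. Rev. D **61**, 125001 (2000); R. Easther, arXiv:2611.11292.

[6] J. Dölz, C. Duhr, B. Kovačić and C. Semper, arXiv:2610.41872.

[7] X. Liu, Y.-Q. Ma and C.-Y. Wang, Phys. Lett. B **779**, 353 (2018); X. Liu and Y.-Q. Ma, Comput. Phys. Commun. **283**, 108565 (2023).

[8] M. Hidding, Comput. Phys. Commun. **269**, 108125 (2021).

[9] D. V. Chudnovsky and G. V. Chudnovsky, in *Computers in Mathematics* (Dekker, 1990), p. 109; J. van der Hoeven, Theor. Comput. Sci. **210**, 199 (1999); J. Symb. Comput. **31**, 717 (2001).

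[10] P. Lairez, M. Mezzarobba and M. Safey El Din, in *Proceedings of ISSAC 2019*, p. 259.

[11] A. Bostan, P. Lairez and B. Salvy, in *Proceedings of ISSAC 2013*, p. 93.

[12] E. C. Sertöz, Math. Comp. **88**, 2987 (2019).

[13] B. Dwork, Publ. Math. IHÉS **12**, 5 (1962).

[14] P. A. Griffiths, Ann. Math. **90**, 460 (1969).

[15] C. T. Simpson, J. Amer. Math. Soc. **3**, 713 (1990); C. Sabbah and C. Schnell, arXiv:2206.08166, Section 2.3, Theorem "Basic estimate".

[16] *A polynomial bound for the zeros of Abelian integrals*, arXiv:2612.22725.

[17] M. F. Atiyah, Commun. Pure Appl. Math. **23**, 145 (1970); I. N. Bernstein, Funct. Anal. Appl. **6**, 273 (1972).

[18] C. De Concini and C. Procesi, *Topics in Hyperplane Arrangements, Polytopes and Box-Splines* (Springer, 2011).

[19] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Mathematics 163 (Springer, 1970); W. Schmid, Invent. Math. **22**, 211 (1973).

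[20] J. A. Carlson and P. A. Griffiths, in *Journées de géométrie algébrique d'Angers* (Sijthoff & Noordhoff, 1980), p. 51.

[21] J. Leray, Bull. Soc. Math. France **87**, 81 (1959).

[22] V. Y. Pan, J. Symb. Comput. **33**, 701 (2002).

[23] D. Harvey and J. van der Hoeven, Ann. Math. **193**, 563 (2021).

[24] R. P. Brent and P. Zimmermann, *Modern Computer Arithmetic* (Cambridge University Press, 2010).
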